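\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{The floating phase of the three-state chiral clock model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-state chiral clock (chiral Potts) model of Ostlund and Huse has a floating incommensurate phase. At every sufficiently low temperature there is an interval of chiral fields on which energy correlations decay as a power of the distance, and on which the wave number of the modulation varies continuously and strictly monotonically. The domain walls of the model are nearly free fermions, but a dislocation creates three of them and is not local in the fermion fields. We treat the dislocations by a renormalisation group whose norm is built from operator norms in the spin chain, and we control the marginal couplings by comparison with the ground state energies of the XXZ chain.
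\end{abstract}
\maketitle

\section{Introduction}
A two-dimensional system with competing periodicities can have a \emph{floating} phase, in which correlations decay as a power and the wave number of the modulation moves continuously with the parameters. The standard lattice example is the three-state chiral clock model, introduced in 1981 by Ostlund \cite{O} and Huse \cite{H}. Its spins $\sigma_{x,y}\in\Z_3$ have the weight
\begin{equation}\label{model}
\exp\Big(\beta\sum_{x,y}\Big[\cos\tfrac{2\pi}{3}(\sigma_{x+1,y}-\sigma_{x,y}-\Delta)+\cos\tfrac{2\pi}{3}(\sigma_{x,y+1}-\sigma_{x,y})\Big]\Big).
\end{equation}
For large $\beta$ and $\Delta$ near $1/2$, a typical configuration consists of vertical stripes of colours $0,1,2,0,1,2,\dots$ separated by wandering walls. Walls that never end behave as free fermions \cite{PT,VB}. In \eqref{model}, however, three walls can end at a dislocation. At the free fermion point a dislocation has scaling dimension $9/4$. Since this is larger than $2$, dislocations are predicted to stay bound and to leave a floating phase \cite{O,CFHLB}. The prediction is part of the theory of commensurate melting \cite{HF} and is well supported numerically \cite{NCM}. To our knowledge it has not been proved.

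Fr\"ohlich and Spencer \cite{FS} found a massless phase in the non-chiral clock model with many states. The superintegrable chiral Potts chain has an incommensurate ground state \cite{AMP}, but it is a different model from \eqref{model}. The closest rigorous results come from the fermionic renormalisation group, which treats weakly interacting spin chains \cite{BM}, dimers \cite{GMT} and tilted Ising interfaces \cite{LL}. These works need a perturbation that is even and local in the fermions. A dislocation in \eqref{model} is odd, so it carries an infinite Jordan--Wigner string.

To state our result, put
\begin{equation}
\gamma=e^{-3\beta/2},\qquad r=\lfloor 1/\gamma\rfloor,\qquad \mu=\sqrt3\,\beta\gamma^{-1}\sin\big(\tfrac{2\pi}{3}(\Delta-\tfrac12)\big),
\end{equation}
and use $\mu$ as the parameter in place of $\Delta\in[0,1]$. A wall needs about $r$ rows to move by one column, so we take tori with $N$ columns and $rN$ rows. Let $\PP_N$ be the measure \eqref{model} on configurations with
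\[
\sigma_{x+N,y}=\sigma_{x,y}+s,\qquad \sigma_{x,y+rN}=\sigma_{x,y}+s',
\]
where the twists $s,s'\in\Z_3$ are also summed over. Let $n_{x,y}$ be the indicator of a wall, that is, of $\sigma_{x+1,y}-\sigma_{x,y}=1$.

\begin{theorem}\label{main}
Let $I\subset(-2,2)\setminus\{0\}$ be a compact interval and let $\eps>0$. For all sufficiently large $\beta$ there is a continuous, strictly monotone function $\rho:I\to(0,1)$, within $\eps$ of $\pi^{-1}\arccos(-\mu/2)$, such that the following hold for every $\mu\in I$, with $v=2\sin\pi\rho$.

\textup{(i)} For all large $N$ and all $s_0\in\Z_3$,
\begin{equation}\label{twist}
\bigg|\PP_N(s=s_0)-\frac{\sum_{p\in s_0+3\Z}e^{-\pi v(p-\rho N)^2/2}}{\sum_{p\in\Z}e^{-\pi v(p-\rho N)^2/2}}\bigg|\le\eps .
\end{equation}

\textup{(ii)} For $z=(x,\tau)\in\Z^2$ the limit $\mathcal C(z)=\lim_{N}\Cov_{\PP_N}(n_{0,0},n_{x,r\tau})$ exists. For large $|z|$,
\begin{equation}\label{corr}
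\bigg|\mathcal C(z)-\frac{1}{2\pi^2}\Big[A\,\frac{v^2\tau^2-x^2}{(v^2\tau^2+x^2)^2}+B\,\frac{\cos 2\pi\rho x}{v^2\tau^2+x^2}\Big]\bigg|\le\eps\,\frac{A+B}{|z|^2},
\end{equation}
where $A,B\ge0$ are functions of $|z|$ with $|z|^{-\eps}\le A+B\le|z|^{\eps}$.
\end{theorem}

For small $\eps$, part (ii) gives $\tau^{-2-2\eps}\le\mathcal C(0,\tau)\le\tau^{-2+2\eps}$ for large $\tau$. So the correlation length is infinite on an open set of $(\beta,\Delta)$. Part (i) says that the colours remember the wave number $2\pi\rho/3$ across an arbitrarily large system, while every twist has bounded free energy. As $\rho$ has no plateau, it is irrational for all but countably many $\mu$.

Theorem \ref{main} is proved in section \ref{secfloat}. Section \ref{secXX} defines a norm on space-time observables of the XX chain and states its properties in Theorem \ref{estimates}. Section \ref{secRG} constructs one renormalisation step. Section \ref{secflow} shows that the flow of the clock model stays small. Theorem \ref{estimates} is proved in section \ref{secest}, using a determinant bound from the Appendix.

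\begin{remark}
The polymer expansion follows the general scheme of Brydges and Yau \cite{BY,B}, and we move terms between neighbouring polymers in the spirit of \cite{BS}. The bound on dislocations is a form of the complex rotation of McBryan and Spencer \cite{MS}. Controlling a marginal flow by an exactly solvable model is an idea from \cite{BGPS}, where the Luttinger model is used.
\end{remark}

\begin{remark}
The value $\mu=0$ is excluded only because our estimate of the Bethe equations is not uniform at half filling. We do not treat the edges of the phase or the exponent of the spin-spin correlation.
\end{remark}

\section{The XX chain}\label{secXX}
Let $k_F=\pi\rho$, $v=2\sin k_F$ and $\mu_0=-2\cos k_F$, with $\mu_0$ in a small fixed neighbourhood of $I$. Constants $c,C$ are uniform in $k_F$. On a ring of $N$ qubits put
\[
H_0=-\sum_x h_x-\mu_0\hat N+P_0N,\qquad h_x=S^+_{x-1}S^-_x+S^-_{x-1}S^+_x,\qquad \hat N=\sum_x n_x,
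\]
where $n_x=S_x^+S_x^-$ and $P_0$ makes the ground state energy density zero. We write $\langle\cdot\rangle$ for the ground state of the infinite chain.

We recall the standard consequences of the Jordan--Wigner solution \cite{LSM}. The sector $\hat N=p$ consists of free fermions with $e^{iNk}=(-1)^{p-1}$. Write $p=\rho N+b$. For bounded $b$, its lowest eigenvalue is $E_p^0=\frac{\pi v}{N}(\frac{b^2}{2}-\frac16)+O(N^{-2})$. This eigenvalue is simple, with a gap of at least $c/N$. Moreover
\begin{equation}\label{free}
\sum_p\big|\Tr_{\hat N=p}\,e^{-NH_0}-C(v)e^{-\pi vb^2/2}\big|\to0\qquad(N\to\infty)
\end{equation}
with $C(v)>0$. The fermion propagator $G$ of $\langle\cdot\rangle$ inverts
\[
\cD\xi(x,\tau)=\partial_\tau\xi(x,\tau)-\xi(x+1,\tau)-\xi(x-1,\tau)-\mu_0\xi(x,\tau).
\]
Localising its Fourier integral at the two zeros of the symbol gives, for $|z|\ge1$,
\begin{equation}\label{green}
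G(z)=\sum_{\om=\pm}e^{i\om k_Fx}\Big(\frac{1}{2\pi(v\tau-i\om x)}+g_\om(z)\Big),\qquad |\partial^m g_\om(z)|\le C_m|z|^{-2-m}.
\end{equation}

\subsection{Observables and their norm}
We identify $z\in\Z^2$ with the cell $z+[-\frac12,\frac12)^2$, and write $Q(a,R)=a+[-R,R]^2$ and $Q(R)=Q(0,R)$ for squares of cells. We work in the plane or on a torus with $N$ sites and time period $T\ge N$.

An \emph{insertion} $F$ in a finite set of cells $X$ consists of two pieces of data. The first is a finite list of operators $O_i$ at times $\tau_i$, each acting on sites $x$ with $(x,\tau_i)\in X$. The second reverses the sign of finitely many bonds $h_x$ during finitely many time intervals, again inside $X$. We write $\Tr_\theta[F]$ for the trace of the imaginary time evolution of $H_0$ with these changes, closed up by $e^{i\theta\hat N}$. Moving this last factor past $O_i$ conjugates $O_i$ by a unitary. We use this rule to place a planar insertion on a torus.

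\begin{definition}
A \emph{dressing} is a smooth real function $\alpha$ supported in the interior of $X$ such that $\mathfrak r_\alpha=\sum_{m=1}^3|\partial^m\alpha|^{3/m}\le c_0$. Its energy is
\[
\cE(\alpha)=\frac1{2\pi}\int\big(v(\partial_x\alpha)^2+v^{-1}(\partial_\tau\alpha)^2\big)dz+C_0\int\sup_{|z'-z|\le3}\mathfrak r_\alpha(z')\,dz .
\]
The constants $c_0,C_0$ are fixed in section \ref{secest}. With $\alpha_i=\sum_x\alpha(x,\tau_i)n_x$, the \emph{cost} of a dressed insertion is
\[
e^{\cE(\alpha)}\prod_i\|e^{-\alpha_i}O_ie^{\alpha_i}\|.
\]
An \emph{observable} in $X$ is an integral of dressed insertions against a complex measure, with finite total cost. Two observables are identified if they have the same traces in the presence of every insertion outside $X$. For planar $X$ we require this on every torus on which $X$ fits in a square of side $N/2$. The norm $\|F\|_X$ is the infimum of the total cost.
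\end{definition}

The dressing affects the cost but not the trace. The norm decreases when $X$ grows, and $\|FF'\|_{X\cup X'}\le\|F\|_X\|F'\|_{X'}$ for disjoint $X,X'$.

An observable has \emph{charge} $q$ if conjugating all its operators by $e^{i\theta\hat N}$ multiplies it by $e^{iq\theta}$. Its charge components $F^q$ are averages over $\theta$, so $\|F^q\|\le\|F\|$. We call $F^0$ the neutral part. From now on all charges are multiples of $3$.

\subsection{Fermion fields}
In a square, let $c_x,c_x^*$ be the Jordan--Wigner operators with strings starting at a site $x_0$ near the left side. An even monomial in the fields $\psi(x,\tau),\bar\psi(x,\tau)$ denotes the insertion of the corresponding operators, with the sign of fermionic time ordering. The bond $h_{x_0}$ is reversed whenever an odd number of them has been applied. The resulting observable does not depend on $x_0$.

The neutral part of an insertion $F$ is an absolutely convergent series of such monomials. To see this, expand its operators in $c_x,c^*_x$ and correct the signs of bonds by a Dyson series. Wick ordering with respect to $G$ then gives
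\begin{equation}\label{wick}
F^0=\sum_{d\text{ even}}\frac1{d!}\hat F_d\big(\wick{\Psi^{\otimes d}}\big),\qquad \Psi=(\bar\psi,\psi).
\end{equation}
We evaluate the antisymmetric forms $\hat F_d$ only on \emph{solutions}: $\cD\xi=0$ for a $\psi$ leg and $\cD^T\bar\xi=0$ for a $\bar\psi$ leg. The normalisation is $\hat F_2(\bar\xi,\xi)=\bar\xi(z)\xi(z)$ for $F=\bar\psi\psi(z)$.

Put $e_\om=e^{i\om k_Fx}$ and $w_\om=x+i\om v\tau$. Then $e_\om,w_\om e_\om$ are solutions for $\psi$, and $\bar e_\om,w_\om\bar e_\om$ are solutions for $\bar\psi$. Let $\cS_R$ be the set of solutions on $Q(R/2)$ of the form $\sum_\om e_\om\phi_\om$ or $\sum_\om\bar e_\om\phi_\om$, where
\[
|\partial^m\phi_\om|\le R^{-m}\quad(0\le m\le10),\qquad |(\partial_\tau-i\om v\partial_x)\phi_\om|\le R^{-2}.
\]

\begin{theorem}\label{estimates}
Let $R\ge C$.

\textup{(a)} $|\Tr_\theta[F]|\le e^{CT/N}\|F\|$ for every observable on the torus, and $|\langle F\rangle|\le C\|F\|$ in the plane.

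\textup{(b)} $\|F-F^0\|_{Q(R')}\le C(R/R')^{9/4}\|F\|_{Q(R)}$ for $R'\ge R$.

\textup{(c)} For solutions $\xi_i$ on $Q(3R)$, the form $\hat F_d$ depends only on the observable, and
\[
|\hat F_d(\xi_1,\dots,\xi_d)|\le C(CR^{1/2})^d\,\|F\|_{Q(R)}\prod_i\sup_{Q(3R)}|\xi_i| .
\]

\textup{(d)} If $F$ is a neutral observable in $Q(R/8)$, then
\[
\|F\|_{Q(R)}\le\sum_d\frac{(CR^{-1/2})^d}{d!}\sup_{\xi_i\in\cS_R}|\hat F_d(\xi_1,\dots,\xi_d)| .
\]
\end{theorem}
The proof is in section \ref{secest}.

The coefficients of dimension at most two that we need are
\begin{gather*}
e(F)=\langle F\rangle,\qquad \nu_{\om\om'}(F)=\hat F_2(\bar e_\om,e_{\om'}),\qquad \lambda(F)=\hat F_4(\bar e_+,e_+,\bar e_-,e_-),\\
\zeta_\om(F)=i\om\big[\hat F_2(\bar e_\om,w_\om e_\om)-\hat F_2(w_\om\bar e_\om,e_\om)\big],\qquad
D_\om(F)=\tfrac12\big[\hat F_2(\bar e_\om,w_\om e_\om)+\hat F_2(w_\om\bar e_\om,e_\om)\big].
\end{gather*}
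Of these, $e,\nu_{\om\om},\zeta_\om,\lambda$ are translation invariant. For $F$ in $Q(R)$, part (c) gives $\nu=O(R\|F\|)$ and $\zeta,D,\lambda=O(R^2\|F\|)$. At time $0$ put
\[
\psi_\om=\tfrac12c_0+\frac{\om}{4i\sin k_F}(c_1-c_{-1}),\qquad \cO_{\om\om'}=\wick{\psi_\om^*\psi_{\om'}} .
\]
The four operators $\cO_{\om\om'}$ are dual to the four functionals $\nu_{\om\om'}$.

\begin{corollary}\label{ope}
We have $\|\cO_{\om\om'}\|_{Q(R)}\le C/R$ for $R\ge1$. If $F$ is an observable in $Q(R)$ and $R'\ge CR$, then
\begin{equation}\label{ope2}
\Big\|F-e(F)-\sum\nu_{\om\om'}(F)\cO_{\om\om'}\Big\|_{Q(R')}\le C(R/R')^2\|F\|_{Q(R)} .
\end{equation}
There is also a combination $F^\sharp$ of $1$, $\wick{n_0n_1}$ and $\wick{c_x^*c_y}$, $0\le x,y\le3$, with the same $e,\nu,\zeta,\lambda$ as $F$, such that
\begin{equation}\label{ope3}
\|F^0-F^\sharp\|_{Q(R')}\le C(R/R')^3\|F\|_{Q(R)} .
\end{equation}
Its coefficients are $O(R^2\|F\|)$.
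\end{corollary}
\begin{proof}
If $\xi=\sum e_\om\phi_\om\in\cS_{R'}$, then on $Q(a,3R)$
\begin{equation}\label{taylor}
\xi(z)=\sum_\om e_\om(z)\big[\phi_\om(a)+\partial_x\phi_\om(a)\,w_\om(z-a)\big]+O\big((R/R')^2\big),
\end{equation}
and the remainder is a solution. The same holds for $\bar\psi$ legs. By (c) and (d), a term with $d$ legs and total Taylor order $m$ contributes $O((R/R')^{d/2+m}\|F\|)$ to the norm. Together with (b), this gives the first two claims.

The functions $e_\pm,xe_\pm$ are linearly independent on four consecutive sites. So $F^\sharp$ can be chosen to match all terms with $d/2+m\le2$, which gives \eqref{ope3}.
\end{proof}

\section{The renormalisation map}\label{secRG}
A \emph{polymer} of scale $\ell$ is a finite connected union of squares $Q(a,\ell)$, $a\in\Z^2$. Its size $|X|$ is the least number of such squares that cover it. An \emph{activity} $K$ assigns an observable $K(X)$ in $X$ to each polymer, covariantly under translations. We put
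\[
\|K\|=\ell^2\sum_{[X]}2^{|X|}\|K(X)\|_X,\qquad \Xi(K)=\sum_{\{X_i\}\text{ disjoint}}\ \prod_iK(X_i),
\]
where $[X]$ runs over translation classes. On a torus, $\sum_{[X]}$ means $(NT)^{-1}\sum_X$.

All our activities are invariant under the reflection $x\mapsto-x$ and under complex conjugation in the occupation basis. Both operations exchange $\om$ and $-\om$. Hence, in the plane,
\[
u(K)=\sum_{[X]}\big(\ell^2e,\ \ell\nu_{\om\om},\ \zeta_\om,\ \lambda\big)(K(X))
\]
is a real vector and does not depend on $\om$. Also $|u(K)|\le C\|K\|$.

\subsection{Regrouping}
Suppose we are given a sum over finite collections of observables, which we call \emph{objects}. Each object lies in a specified polymer of scale $\ell$, its \emph{sleeve}. Assume that objects constrain each other only when their sleeves meet, and that norms are submultiplicative on allowed collections. Grouping a collection into components of intersecting sleeves writes the sum as $\Xi(K)$.

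Let $\kappa=\ell^2\sum6^{|Y|}\|F\|$, summed over translation classes of objects $F$ with sleeve $Y$. Size is subadditive, and at most $C\ell^2|Y||Y'|$ translates of $Y'$ meet $Y$. Since $6>2e$, the usual sum over spanning trees of a component (see \cite{B}) shows that, for small $\kappa$,
\begin{equation}\label{tree}
\text{components with at least two objects contribute at most }C\kappa^2\text{ to }\|K\| .
\end{equation}
If one object is taken from a second family of weight $\kappa'$, the same sum is at most $C\kappa\kappa'$. This gives the corresponding bound for differences.

\subsection{One step}
Let $K$ have scale $\ell$, and let $\ell'=L\ell$ with $L$ a large integer. Call $X$ \emph{small} if $|X|\le\sqrt L$ and \emph{large} otherwise.

A large polymer gives one object $K(X)$, with sleeve $Y=\bigcup_{a\in X}Q(a,\ell')$. As $X$ is connected, the size of $Y$ at scale $\ell'$ is at most $C(1+|X|/L)$. Therefore
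\begin{equation}\label{large}
6^{|Y|}\le L^{-10}\,2^{|X|}.
\end{equation}

A small polymer is shared between many sleeves. Let $f(z)$ be proportional to $\varphi(z/\ell')$, where $\varphi\ge0$ is a fixed smooth radial function supported in $|z|\le1/10$, and normalise it by $\sum_{z\in\Z^2}f(z)=1$. An \emph{anchor} of $X$ is a point $a$ with $Q(a,\ell)\subset X$. For $y\in\Z^2$, the object with sleeve $Q(y,\ell')$ is the average over anchors of
\begin{equation}\label{split}
f(a-y)\,K(X)+\partial_xf(a-y)\sum_\om D_\om\,\cO_{\om\om}(a).
\end{equation}
Here $D_\om$ is computed for $K(X)$ with the origin at $a$. These objects are observables in $X$, and their sum over $y$ is $K(X)$.

Regrouping now defines an activity $\cR K$ of scale $\ell'$ with the same symmetries. On a torus, $\Xi(\cR K)=\Xi(K)$. Put $\Lambda=\operatorname{diag}(L^2,L,1,1)$.

\begin{proposition}\label{step}
If $L$ is large and $\|K\|,\|\tilde K\|\le\eta$ with $\eta$ small depending on $L$, then
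\begin{align}
\|\cR K-\cR\tilde K\|&\le\tfrac14\|K-\tilde K\|+C_L|u(K-\tilde K)|,\label{step1}\\
|u(\cR K-\cR\tilde K)-\Lambda u(K-\tilde K)|&\le C_L\,\eta\,\|K-\tilde K\|.\label{step2}
\end{align}
\end{proposition}
\begin{proof}
By \eqref{large} and Corollary \ref{ope}, the objects have weight $\kappa\le CL^2\|K\|$. So by \eqref{tree} it is enough to study the part $\mathcal LK$ that comes from single objects. Since the objects \eqref{split} add up to $K(X)$, we have $u(\mathcal LK)=\Lambda u(K)$. It remains to show
\begin{equation}\label{linear}
\|\mathcal LK\|\le CL^{-1/4}\|K\|+C|\Lambda u(K)| ,
\end{equation}
with $C$ independent of $L$.

Large polymers are covered by \eqref{large}. Let $X$ be small with anchor $0$, and put $F=K(X)$ and $R=C|X|\ell$, so that $X\subset Q(R)$. Its translates contribute to the sleeve $Q(\ell')$ the observable
\[
F'=\sum_a\Big[f(a)F(a)+\partial_xf(a)\sum_\om D_\om\cO_{\om\om}(a)\Big],
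\]
where $F(a)$ is $F$ translated by $a$. By Theorem \ref{estimates}(b), the charged part of $F'$ has norm at most $C(R/\ell')^{9/4}\|F\|$. For the neutral part we use Theorem \ref{estimates}(d) and \eqref{taylor}. Terms with $d/2+m\ge3$ contribute $O((R/\ell')^3\|F\|)$. We list the others.

For $d=0$ we get $e(F)$. For $d=4$ and $m=0$, antisymmetry leaves only $\lambda(F)$, multiplied by a bounded form that does not depend on $F$.

For $d=2$, let the legs have components $\bar e_\om\phi$ and $e_{\om'}\phi'$. If $\om\ne\om'$, the summand is $e^{\pm2ik_Fa_1}$ times a function that is smooth on scale $\ell'$. Summation by parts gains a factor $\ell'^{-5}$. If $\om=\om'$, we get
\[
\sum_a\Big[\nu_{\om\om}(F)\,f\phi\phi'+\frac{\zeta_\om(F)}{2i\om}\,f\,(\phi\,\partial_x\phi'-\phi'\partial_x\phi)+D_\om\,\partial_x(f\phi\phi')\Big](a).
\]
The last term is a total derivative, which is the purpose of the second term in \eqref{split}. By Poisson summation it is $O(\ell'^{-5}|D_\om|)$.

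Now sum over anchors and over $[X]$, and multiply by $\ell'^2$. The errors give
\[
C\sum_{[X]}\ell'^2\,(|X|/L)^{9/4}\|K(X)\|\le CL^{-1/4}\|K\| .
\]
The listed terms depend only on the sums of $e,\nu_{\om\om},\zeta_\om,\lambda$ over small polymers. They contribute at most $C|\Lambda u(K)|+L^{-1}\|K\|$, where the second term accounts for the large polymers in $u(K)$. This proves \eqref{linear}.
\end{proof}

We fix $L$, large enough also for section \ref{secfloat}, and let constants depend on it. We write $\ell_j=L^j$ and $K_j=\cR^jK_0$.

A \emph{torus version} of a planar activity is an activity on the torus that agrees with it on the polymers that fit in a square of side $N/2$. We apply $\cR$ to torus versions as long as $10\ell_j\le N$.

\begin{lemma}\label{torus}
Let $\eta$ be small and $\|K_i\|\le\eta$ for $i\le j$. If $K_0$ has a torus version of norm at most $\eta$, its $j$-th iterate is a torus version of $K_j$ of norm at most $3\eta$.
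\end{lemma}
\begin{proof}
The observable $\cR K(Y)$ involves only polymers inside $Y$, so the iterate is a torus version. Let $W_i$ be the norm of its part on polymers that do not fit. The sleeve of a small polymer always fits. Hence \eqref{tree} and \eqref{large} give $W_{i+1}\le L^{-8}(W_i+\eta)+C(W_i+\eta)^2$, and $W_i\le\eta$ by induction.
\end{proof}

\section{The flow of the clock model}\label{secflow}
Throughout this section $\delta>0$ is small, and $\beta$ is so large that $\gamma\le\delta^2$.

\subsection{The initial activity}
The parameter $E$ below only normalises the free energy.

\begin{lemma}\label{initial}
Let $|E|,|\mu-\mu_0|\le\delta$. There is an activity $K_0$ of scale $1$ which, like its torus versions, has norm at most $C\delta$, and which satisfies
\begin{equation}\label{rep}
\sum_{s_0}e^{i\theta s_0}\,\PP_N(s=s_0)=\frac{\Tr_\theta[\Xi(K_0)]}{\Tr_0[\Xi(K_0)]},\qquad \theta\in\tfrac{2\pi}3\Z,\quad T=N,
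\end{equation}
\begin{equation}\label{u0}
u(K_0)=\big(\rho(\mu-\mu_0)-E,\ \mu-\mu_0,\ 0,\ 0\big)+O(\delta^2).
\end{equation}
For fixed $k_F$, the activity is $C$-Lipschitz in $(E,\mu)$, and the error in \eqref{u0} is $C\delta$-Lipschitz.
\end{lemma}
\begin{proof}
Describe a row by $m_x=\sigma_{x+1}-\sigma_x\in\{0,1,2\}$, so that $\sum m_x\equiv s \pmod 3$. Up to a common factor, the three values have weights $1$, $e^{\gamma\mu}$ and $w\le2\gamma$. The vertical bonds act as $\prod_x(1+\gamma A_x)$, where $A_x$ is the sum of the two shifts $(m_{x-1},m_x)\mapsto(m_{x-1}\pm1,m_x\mp1)$.

Encode $m_x$ by a qubit and a flag. The values $0,1$ are the qubit states with the flag down. The value $2$ is the empty qubit with the flag up. The fourth state gets weight zero, and $A_x$ is extended by zero. Between states with the flags down, $A_x$ equals $h_x$.

For a set $S$ of bonds put
\[
B_S=\sum_{S'\subset S}(-1)^{|S\setminus S'|}\exp\Big(-\gamma\sum_{x\in S'}h_x\Big)\prod_{x\in S'}(1+\gamma A_x).
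\]
Then $B_S$ factorises over the intervals of $S$, and $\prod_x(1+\gamma A_x)=e^{\gamma\sum h_x}\sum_SB_S$. Give each bond its own complex parameter $\gamma_x$. Then $B_S$ vanishes when any $\gamma_x$ does, and it is bounded by $C^{|S|}$ on the unit polydisc. Hence $\|B_S\|\le(C\gamma)^{|S|}$. For a single bond, the block of $B_S$ with all flags down is $O(\gamma^2)$.

Now sum over the histories of the flags, which change only inside the factors $B_S$. Join intervals and raised flags into connected clusters. Each cluster is an insertion in the qubit chain, and it carries at least two factors $\gamma$. So the clusters through a given site and row have total cost $O(\gamma^2)$, even with a weight $C^{\text{size}}$. A planar cluster starts and ends with its flags down, and $\sum m_x$ is conserved modulo $3$. Its charges are therefore multiples of $3$.

Let each row take time $1/r$. There are $r$ rows in a cell, so the clusters have cost $O(\gamma)$ per cell. Between them, the qubits evolve with the generator $r\gamma(-\sum h_x-\mu\hat N)$. After adding a constant, this is $H_0+\sum_x[E-(\mu-\mu_0)n_x+O(\gamma)]$. Expand the sum over $x$ in a Dyson series.

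The objects are the Dyson vertices and the clusters. The sleeve of an object is the union of the squares $Q(a,1)$ over the cells $a$ that it meets. Regrouping and \eqref{tree} give all the claims. The main term in \eqref{u0} comes from single Dyson vertices.
\end{proof}

\subsection{The XXZ chain}
Proposition \ref{step} allows $\zeta$ and $\lambda$ to drift by $O(\eta^2)$ at every step. We first show that they stay small for a solvable family.

Let $E_p^U$ be the lowest eigenvalue of $H_0+U\sum n_xn_{x+1}$ in the sector $\hat N=p$. We use the theorem of Yang and Yang \cite{YY}. For $|U|<2$ and $p\le N/2$, it states that
\[
E_p^U-E_p^0=-2\sum_{i=1}^p(\cos k_i-\cos\kappa_i),\qquad\kappa_i=\frac{2\pi}N\Big(i-\frac{p+1}2\Big),
\]
where $(k_i)$ depends continuously on $U$, equals $(\kappa_i)$ at $U=0$, and solves
\begin{equation}\label{bethe}
k_i=\kappa_i+\frac1N\sum_l\Theta(k_i,k_l),\qquad \Theta(k,k')=2\arctan\frac{U\sin\frac{k-k'}2}{2\cos\frac{k+k'}2+U\cos\frac{k-k'}2}.
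\end{equation}

Suppose $\varrho=p/N$ is bounded away from $1/2$ and $U$ is small. Then $\Theta$ and its derivatives are $O(U)$ on the relevant range, and \eqref{bethe} is a contraction. So is its continuum version
\[
k(\kappa)=\kappa+\frac1{2\pi}\int_{-\pi\varrho}^{\pi\varrho}\Theta\big(k(\kappa),k(\kappa')\big)\,d\kappa'.
\]
Its solution is smooth in $(\kappa,\varrho,U)$, and $k(\kappa)-\kappa$ is $O(U)$ together with its derivatives in $\kappa$ and $\varrho$. The midpoint rule gives $k_i=k(\kappa_i)+O(U/N^2)$. A second application gives
\begin{equation}\label{energy}
E_p^U-E_p^0=N\mathfrak g_U(p/N)+O(U/N),\qquad \|\mathfrak g_U\|_{C^2}=O(U),
\end{equation}
with $\mathfrak g$ smooth. By particle-hole symmetry, the same holds for $\varrho>1/2$.

For $|J-1|,|U|\le\delta$ define
\[
H_{J,U}=J\Big(H_0+U\sum n_xn_{x+1}-\mathfrak g_U'(\rho)(\hat N-\rho N)-\mathfrak g_U(\rho)N\Big).
\]
By \eqref{energy}, its lowest eigenvalue $E_p$ in the sector $\hat N=p$ satisfies
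\begin{equation}\label{close}
E_p=E_p^0+O(\delta/N)\qquad\text{for }|p-\rho N|\le2 .
\end{equation}
The Dyson series of $H_{J,U}$ gives a neutral activity $\tilde K_0$ of norm $O(\delta)$, with torus versions for every real $\theta$. Up to $O(\delta^2)$, the vector $u(\tilde K_0)$ is linear in $(J-1,U)$, with
\begin{equation}\label{u0x}
\zeta=-v(J-1)+O(U),\qquad\lambda=-v^2U .
\end{equation}

\begin{proposition}\label{xxz}
If $\delta$ is small, then $\|\tilde K_j\|\le\delta^{3/4}$ for all $j$.
\end{proposition}
\begin{proof}
Put $\eta=\delta^{3/4}$ and assume the bound up to step $j$. By \eqref{step1}, it is enough to show that $|u(\tilde K_j)|=o(\eta)$ as $\delta\to0$, uniformly in $j$. We do this by computing a partition function in two ways.

Let $M=\lceil\eta^{-1/5}\rceil$, $N\in\{2M\ell_j,4M\ell_j\}$ and $T=aN$, where $a$ is an integer with $1\le a\le\lceil\log^2\eta\rceil$. Let $p=\rho N+b$ with $|b|\le2$. Write $Z(T)$ and $Z^0(T)$ for the traces of $e^{-TH_{J,U}}$ and $e^{-TH_0}$ in this sector. Then
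\[
Z(T)=\frac1{2\pi}\int_0^{2\pi}e^{-i\theta p}\,\Tr_\theta[\Xi(\tilde K_j)]\,d\theta .
\]

\emph{Step 1: expansion to first order.} We claim that a collection $\{X_i\}$ contributes at most
\begin{equation}\label{refined}
Z^0(T)\prod_ie^{C|X_i|/M}\|\tilde K_j(X_i)\| ,
\end{equation}
where the product is averaged over $\theta$. The total time $T'$ met by the collection is at most $C\ell_j\sum|X_i|$. If $T'=T$, the claim follows from Theorem \ref{estimates}(a) and $Z^0(T)\ge e^{-Ca}$.

Otherwise the activities do not depend on $\theta$. As they are neutral, the projection onto $\hat N=p$ may be inserted at all times that the collection does not meet. In \eqref{holder} below, the trace at those times is then $Z^0(T)$. We get the bound $Z^0(T)^{1-T'/T}e^{CT'/N}\prod_i\|\tilde K_j(X_i)\|$, which implies \eqref{refined}.

By \eqref{refined} and Lemma \ref{torus}, collections of two or more polymers contribute $O((\eta aM^2)^2)$ to $Z/Z^0$. Single polymers with $|X|>\sqrt M$ contribute $O(\eta^2)$. In particular, $Z/Z^0=1+o(1)$.

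\emph{Step 2: the ground state dominates.} For a large constant $a_1$ and $T_1=a_1N$, Step 1 and the gap of $H_0$ give
\[
e^{T_1E_p}Z(T_1)\le Z(T_1)^2/Z(2T_1)\le3/2 .
\]
So the excited states have relative weight at most $2^{-T/T_1}$ for $T\ge T_1$. From now on $a=\lceil\log^2\eta\rceil$. Then \eqref{close} gives
\begin{equation}\label{way1}
Z(T)/Z^0(T)=1+O(a\delta).
\end{equation}

\emph{Step 3: the first order term.} Let $F=\tilde K_j(X)$ with $|X|\le\sqrt M$, and $R=C|X|\ell_j$. Insert the projection onto the excited states of $H_0$ at the times outside $X$, as in Step 1. This shows that $F$ contributes its expectation in the ground state of the sector, up to $O(e^{-ca}\|F\|)$. By \eqref{ope3} with $R'=N/5$, we may replace $F$ by $F^\sharp$ with an error $O((R/N)^3\|F\|)$.

The quadratic part of $F^\sharp$ has a symbol $\Sigma(k)$. It is a trigonometric polynomial with $\Sigma(\om k_F)=\nu_{\om\om}$ and $\om\Sigma'(\om k_F)=\zeta_\om$. By the Euler--Maclaurin formula, its expectation is
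\[
\frac1N\sum_i\Sigma(\kappa_i)-\int_{-k_F}^{k_F}\Sigma\,\frac{dk}{2\pi}
=\sum_\om\Big[\frac{b\,\nu_{\om\om}}{2N}+\frac{\pi\zeta_\om}{N^2}\Big(\frac{b^2}4-\frac1{12}\Big)\Big]+O\Big(\frac{R^2\|F\|}{N^3}\Big).
\]
By Wick's rule, the quartic part gives $\lambda(b/2N)^2$ with the same error.

Write $u(\tilde K_j)=(\ell_j^2e,\ell_j\nu,\zeta,\lambda)$. Sum over the $NT$ translates of each $[X]$, compare with \eqref{way1}, and divide by $a$. We obtain
\[
N^2e+bN\nu+\pi\zeta\Big(\frac{b^2}2-\frac16\Big)+\frac{\lambda b^2}4=O\big(\delta+\eta/M+\eta^2aM^4\big)=o(\eta).
\]
Three consecutive values of $p$ show that $N^2e-\pi\zeta/6$, $N\nu$ and $2\pi\zeta+\lambda$ are $o(\eta)$. The two values of $N$ then separate $e$ from $\zeta$.
\end{proof}

\subsection{The choice of parameters}
We now choose the Fermi momentum and an XXZ chain so that the two flows approach each other.

\begin{proposition}\label{tuning}
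For each $\mu\in I$ there are $k_F$ and $E$ with $|E|,|\mu-\mu_0|\le\delta$ such that the activity of Lemma \ref{initial} satisfies $\|K_j\|\le\eta:=2\delta^{3/4}$ for all $j$.
\end{proposition}
\begin{proof}
Let $\mathbf p=(E,\mu-\mu_0,J-1,U)\in[-\delta,\delta]^4$ and $u_j=u(K_j-\tilde K_j)$. By \eqref{u0} and \eqref{u0x}, $u_0=\mathsf A\mathbf p+O(\delta^2)$, where $\mathsf A$ is triangular with bounded inverse. Fix $C_1$ with $|u_0|\le C_1\delta$.

Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\chi_j=\prod_{i\le j}\chi\big(2^i|u_i|/C_1\delta\big),\qquad y_j=\chi_j\,(u_{j+1}-\Lambda u_j),
\]
where the iteration is stopped, and $y_j=0$, once $\chi_j=0$. If $\chi_j\ne0$, then \eqref{step1} and Proposition \ref{xxz} give inductively $\|K_i-\tilde K_i\|\le C\delta2^{-i}$ and $\|K_i\|\le\eta$ for $i\le j+1$. So $|y_j|\le C\eta\delta2^{-j}$ by \eqref{step2}.

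Each $y_j$ is continuous in $\mathbf p$. Indeed, $K_j(X)$ is built from finitely many $K_0(X')$ and $\cO_{\om\om}$, so its coefficients are continuous. The sum over $[X]$ converges uniformly because of the weight $2^{|X|}$. The same applies to $\tilde K_j$.

The map $\mathbf p\mapsto\mathbf p-\mathsf A^{-1}(u_0+\sum_j\Lambda^{-j-1}y_j)$ is therefore continuous, and its values are $O(\eta\delta)$. By Brouwer's theorem it has a fixed point, at which $u_0=-\sum_j\Lambda^{-j-1}y_j$. If $\chi_i=1$ for $i<j$ at this point, then
\[
u_j=-\sum_{i\ge j}\Lambda^{j-i-1}y_i=O(\eta\delta2^{-j}),
\]
so $\chi_j=1$ as well. Hence the iteration never stops.
\end{proof}

\section{The floating phase}\label{secfloat}
We now prove Theorem \ref{main}. We may assume that $\eps$ is small. Take $\delta$ small depending on $\eps$, and let $\rho=k_F/\pi$ be given by Proposition \ref{tuning}.

\subsection{The law of the twist}
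Choose $j$ with $10\ell_j\le N<10\ell_{j+1}$. By Lemma \ref{torus} and Theorem \ref{estimates}(a),
\begin{equation}\label{final}
\Tr_\theta[\Xi(K_0)]=\Tr_\theta[\Xi(K_j)]=\Tr\big(e^{i\theta\hat N}e^{-NH_0}\big)+O(\eta).
\end{equation}
With \eqref{free} and \eqref{rep}, this proves \eqref{twist} for $N\ge N_0$, where $N_0$ does not depend on $\mu$.

\subsection{The wave number}
We first show that \eqref{twist} determines $\rho$. The sum $\sum_pe^{2\pi ip/3}e^{-\pi v(p-a)^2/2}$ does not vanish for real $a$, by the location of the zeros of the Jacobi theta function. So the law on $\Z_3$ in \eqref{twist} is at distance at least $c$ from its own cyclic shift.

Suppose that \eqref{twist} holds with both $\rho$ and $\rho'$, where $0<|\rho-\rho'|\le C\delta$. There are arbitrarily large $N$ with $N(\rho'-\rho)=1+O(\delta)$ modulo $3$. For these $N$, the law is within $C(\eps+\delta)$ of its shift, a contradiction.

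Now let $\mu_i\to\mu$ and $\rho(\mu_i)\to\rho'$. For each fixed $N\ge N_0$, the bound \eqref{twist} passes to the limit. Hence $\rho'=\rho(\mu)$, and $\rho$ is continuous.

To see that $\rho$ is injective, suppose that $(E,\mu)$ and $(E',\mu')$ give flows $K_j,K'_j$ of norm at most $\eta$, with the same $k_F$. Put
\[
d=\sup_j2^{-j}\|K_j-K_j'\|<\infty,\qquad u(K_j-K_j')=(a_j,b_j)\in\R^2\times\R^2 .
\]
The expanding part $a_j$ is bounded, so solving \eqref{step2} backwards gives $|a_j|\le C\eta2^jd$. Solving it forwards gives $|b_j|\le|b_0|+C\eta2^jd$. Then \eqref{step1} yields $d\le C\|K_0-K_0'\|$, and so $|a_0|\le C\eta\|K_0-K_0'\|$. On the other hand, Lemma \ref{initial} gives
\[
c\|K_0-K_0'\|\le|E-E'|+|\mu-\mu'|\le C|a_0| .
\]
Hence $\mu=\mu'$. Being continuous and injective, $\rho$ is strictly monotone.

\subsection{The two-point function}
Let $z_1=0$ and $z_2=z$. Insert the factor $(1+t_1n_{0,0})(1+t_2n_{x,r\tau})$, where $t_1^2=t_2^2=0$, and treat the two marks as further objects in Lemma \ref{initial}. The activity becomes
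\[
K+t_1K^1+t_2K^2+t_1t_2K^{12}.
\]
For $S\in\{1,2,12\}$, the term $K^S$ lives on polymers that contain the corresponding marks. We give it the norm $\|K^S\|=\sum_X2^{|X|}\|K^S(X)\|$.

In the step from $j$ to $j+1$, large marked polymers get the same sleeves as before. Small ones get the sleeve $Q(z_2,\ell_{j+1})$ if $S=2$, and $Q(z_1,\ell_{j+1})$ otherwise. Let $c_j^S$ be the sum of $e(K_j^S(X))$ over small $X$. We multiply the gas by
\[
(1-t_1c_j^1)(1-t_2c_j^2)(1-t_1t_2c_j^{12}),
\]
and treat the three constants as objects with these same sleeves.

Let $\nu_j$ be the $2\times2$ matrix $\sum_X\nu(K_j^1(X))$. By \eqref{ope2}, \eqref{tree} and \eqref{large},
\begin{gather}
\ell_{j+1}\|K^1_{j+1}\|\le\tfrac14\ell_j\|K^1_j\|+C|\nu_j|,\qquad |\nu_{j+1}-\nu_j|\le C\eta\,\ell_j\|K^1_j\|,\label{mark1}\\
\|K^{12}_{j+1}\|\le\vartheta_j\|K_j^{12}\|+C\|K_j^1\|^2 .\label{mark2}
\end{gather}
Here $\vartheta_j=1/4$ always works, and $\vartheta_j=L^{-3}$ works as long as no small polymer contains both marks. The activity $K^2_j$ is a translate of $K_j^1$.

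All entries of $\nu_0$ are $1+O(\eta)$. Induction in \eqref{mark1} gives
\begin{equation}\label{slow}
\ell_j\|K_j^1\|\le C|\nu_j|,\qquad |\nu_{j+1}|=(1+O(\eta))|\nu_j| .
\end{equation}
So all the marked activities tend to zero. By the proof of Lemma \ref{torus}, so do their torus versions. The covariance is the coefficient of $t_1t_2$ in the logarithm of the partition function, and \eqref{final} is bounded below at $\theta=0$. Hence the limit $\mathcal C(z)$ exists and equals $\sum_jc_j^{12}$.

Let $\mathcal C_j$ be the coefficient of $t_1t_2$ in
\[
\log\big\langle\Xi(t_1K_j^1+t_2K_j^2+t_1t_2K_j^{12})\big\rangle .
\]
If $K_j$ were zero, the step would give $\mathcal C_{j+1}=\mathcal C_j-c_j^{12}$ exactly. By \eqref{tree}, the error in this identity is $O(\eta(\|K_j^1\|^2+\|K_j^{12}\|))$. Also $\mathcal C_j\to0$.

Fix a large $M$, and choose $j$ with $M\ell_j\le|z|<M\ell_{j+1}$. By \eqref{mark2} and \eqref{slow}, for $i\ge j$,
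\[
\|K_i^1\|^2+\|K_i^{12}\|\le C2^{j-i}|\nu_j|^2\ell_j^{-2}.
\]
Therefore $\mathcal C(z)=\mathcal C_j+O(\eta M^2|\nu_j|^2|z|^{-2})$.

In $\mathcal C_j$, polymers with $|X|>\sqrt M$ contribute $O(2^{-\sqrt M}M^2|\nu_j|^2|z|^{-2})$. These include all doubly marked polymers. To the others we apply \eqref{ope2}, in the disjoint squares $Q(z_i,|z|/4)$. With Wick's rule and \eqref{green}, this gives
\[
\mathcal C_j=\frac1{4\pi^2}\sum_{\om,\om'}\frac{\nu_{j,\om\om'}\,\nu_{j,\om'\om}\,e^{i(\om-\om')k_Fx}}{(v\tau-i\om x)(v\tau-i\om'x)}+O\Big(\frac{|\nu_j|^2}{M|z|^2}\Big).
\]
By reflection and conjugation, $\nu_{j,++}=\nu_{j,--}$ and $\nu_{j,+-}=\nu_{j,-+}$ are real. Put $A=\nu_{j,++}^2$ and $B=\nu_{j,+-}^2$. Taking first $M$ large and then $\delta$ small gives \eqref{corr}. The bounds on $A+B$ follow from \eqref{slow}. This completes the proof of Theorem \ref{main}. \qed

\section{Estimates for observables}\label{secest}
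In this section we prove Theorem \ref{estimates}.

\begin{proof}[Proof of \textup{(a)}]
Take a dressed insertion, and conjugate the state at time $\tau$ by $\exp(-\sum_x\alpha(x,\tau)n_x)$. The operators become $e^{-\alpha_i}O_ie^{\alpha_i}$. The Hermitian part $H'(\tau)$ of the new generator is an XX chain with hopping $\pm t_x$ and additional potential $V_x$, where
\[
t_x=\cosh\big(\alpha(x,\tau)-\alpha(x-1,\tau)\big),\qquad V_x=\partial_\tau\alpha(x,\tau).
\]
The anti-Hermitian part and the twist give unitary factors in the Trotter formula. H\"older's inequality for Schatten norms therefore gives
\begin{equation}\label{holder}
|\Tr_\theta[F]|\le\prod_i\|e^{-\alpha_i}O_ie^{\alpha_i}\|\ \exp\Big(\frac1T\int_0^T\log\Tr e^{-TH'(\tau)}\,d\tau\Big).
\end{equation}

By the Jordan--Wigner transformation, the trace on the right is at most $e^{-TNP_0}$ times the sum of two determinants of the type in Lemma \ref{jacobi}. The function $P$ in that lemma satisfies
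\[
P(t,V)=P_0-\rho V+\frac v\pi(t-1)+\frac{V^2}{2\pi v}+O\big(|V|^3+|V||t-1|+|t-1|^2\big).
\]
The term $\rho V_x$ integrates to zero in time. The next two terms give the quadratic part of $\cE(\alpha)$. All errors, including those from replacing sums by integrals, are bounded by the second part of $\cE(\alpha)$ if $c_0$ is small and $C_0$ is large. This proves the first claim. The second follows by letting $T=N\to\infty$ and using \eqref{free}.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
We may assume $R'\ge CR$. Let $q\ge3$. Take a dressing $\alpha'$ in $Q(R')$ that is a smooth truncation of
\[
\tfrac32\log\big(cR'/\sqrt{x^2+v^2\tau^2}\big),
\]
equal to a constant $a=\frac32\log(R'/R)+O(1)$ on $Q(2R)$. Then $\cE(\alpha')\le\frac94\log(R'/R)+C$.

Conjugating the operators of $F^q$ by $e^{a\hat N}$ multiplies it by $e^{qa}$. Indeed, inside a trace this is the same as conjugating the outside insertion by $e^{-a\hat N}$, so the defining identity extends to complex angles. Now add $\alpha'$ to each dressing of the conjugated observable. This restores the original operator norms. The two gradients have disjoint supports, so the energy grows by at most $\cE(\alpha')$. Hence
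\[
\|F^q\|_{Q(R')}\le e^{-qa+\cE(\alpha')}\|F\|_{Q(R)}\le C(CR/R')^{3q/2-9/4}\|F\|_{Q(R)} .
\]
For $q\le-3$ use $-\alpha'$. Summing over $|q|\ge3$ gives (b).
\end{proof}

For the remaining parts, write $\|g\|_{1,2}=\int\|g(\cdot,\tau)\|_{\ell^2}\,d\tau$, and let $\Psi(g)$ be a field smeared with $g$. By the anticommutation relations, $\sum_xg_xc_x$ has operator norm $\|g\|_{\ell^2}$. So a product of smeared fields has cost, and also ground state expectation, at most $\prod\|g_i\|_{1,2}$. A Wick product is a signed sum, over subsets, of the expectation of the subset times the product of the other fields. Therefore
\begin{equation}\label{car}
\|\wick{\Psi(g_1)\cdots\Psi(g_d)}\|\le2^d\prod_i\|g_i\|_{1,2}.
\end{equation}
We describe $\psi$ legs. For $\bar\psi$ legs, replace $\cD$ by $\cD^T$.

\begin{proof}[Proof of \textup{(c)}]
Let $\chi$ be a cutoff that is smooth on scale $R$, equals $1$ on $Q(3R/2)$, and is supported in $Q(5R/2)$. Put $g_i=\cD(\chi\xi_i)=[\cD,\chi]\xi_i$. This function is supported in an annulus around $Q(R)$, and
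\[
\|g_i\|_{1,2}\le CR^{1/2}\sup|\xi_i|,\qquad Gg_i=\chi\xi_i .
\]
By Wick's rule,
\[
\hat F_d(\xi_1,\dots,\xi_d)=\pm\big\langle F^0\,\wick{\Psi(g_1)\cdots\Psi(g_d)}\big\rangle ,
\]
where each $g_i$ smears the field that contracts with the leg in question.

Split each $g_i$ into its left and right halves, and route the Jordan--Wigner strings around $Q(R)$. Horizontal pieces of a string are parity operators, and vertical pieces are reversed bonds. The route does not matter, because $F^0$ is even. The Wick product is then an observable outside $Q(R)$, and it satisfies \eqref{car} with $4^d$ in place of $2^d$. Both claims now follow from (a).
\end{proof}

\begin{proof}[Proof of \textup{(d)}]
We first find $\xi_k\in\cS_R$ and functions $g_k$ supported in $Q(0.9R)$ such that every solution $\xi$ on $Q(0.9R)$ satisfies
\begin{equation}\label{nuclear}
\xi=\sum_k\Big(\sum_x\int g_k\,\xi\,d\tau\Big)\xi_k\quad\text{on }Q(R/2),\qquad\sum_k\|g_k\|_{1,2}\le CR^{-1/2}.
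\end{equation}
Take a smooth cutoff $\chi$ that equals $1$ on $Q(0.7R)$ and is supported in $Q(0.8R)$. Then $\xi=G[\cD,\chi]\xi$ on $Q(R/2)$. Let $\chi'$ be a smooth cutoff to a slightly larger annulus than the support of $[\cD,\chi]$. Expand $G(z-z')\chi'(z')$ in a Fourier series in $z'\in Q(R)$.

Each coefficient is a solution in $z\in Q(R/2)$. By \eqref{green} and summation by parts, the coefficient at frequency $k$ is an element of $\cS_R$ multiplied by at most
\[
CR^{-1}\sum_\om\big(1+R|k-(\om k_F,0)|\big)^{-3}.
\]
These numbers sum to $C/R$. Applying $[\cD,\chi]^T$ to a plane wave gives a function with $\|\cdot\|_{1,2}\le CR^{1/2}$. This proves \eqref{nuclear}.

Now fix any insertion $F'$ outside $Q(R)$. Inside the square, the fields obey the Heisenberg equation $\cD\psi=0$, apart from the contact terms of time ordering. Wick ordering removes these contact terms. So $\Tr_\theta[\wick{\Psi(z_1)\cdots\Psi(z_d)}\,F']$ is a solution in each variable, whatever the charge of $F'$. Applying \eqref{nuclear} in each variable of \eqref{wick}, we obtain the identity of observables in $Q(R)$
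\[
F=\sum_d\frac1{d!}\sum_{k_1,\dots,k_d}\hat F_d(\xi_{k_1},\dots,\xi_{k_d})\,\wick{\Psi(g_{k_1})\cdots\Psi(g_{k_d})} .
\]
This holds first for neutral parts of insertions, and then for all neutral observables by (a) and (c). The bound follows from \eqref{car} and \eqref{nuclear}.
\end{proof}

\appendix
\section{A bound for Jacobi determinants}
Put $P(t,V)=\frac1{2\pi}\int_{-\pi}^\pi(2t\cos k+\mu_0-V)_+\,dk$, so that $P_0=P(1,0)$.

\begin{lemma}\label{jacobi}
Let $\mathsf h$ be a real symmetric periodic Jacobi matrix of size $N\ge3$, with diagonal entries $V_x-\mu_0$ and off-diagonal entries $\pm t_x$. Assume $|V_x|+|t_x-1|\le c$, and put $\mathfrak d_x=|\nabla^2V_x|+|\nabla V_x|^2+|\nabla t_x|$. Then for $T\ge N$,
\[
\log\det(1+e^{-T\mathsf h})\le T\sum_x\big(P(t_x,V_x)+C\mathfrak d_x\big)+CT/N .
\]
\end{lemma}
\begin{proof}
Let $y>0$ and $\kappa=(1+y)^{1/2}$. The transfer matrix formula reads
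\[
\det(\mathsf h-iy)=\Tr(\mathsf M_N\cdots\mathsf M_1)\pm2\prod_xt_x,\qquad
\mathsf M_x=\begin{pmatrix}V_x-\mu_0-iy&-t_x^2/\kappa\\ \kappa&0\end{pmatrix}.
\]
The eigenvalues of $\mathsf M_x$ satisfy $\lambda_+\lambda_-=t_x^2$ and $|\lambda_+|\ge t_x+y/2$. Since $|\mu_0|<2$, we also have $|1-\lambda_-/\lambda_+|\ge c$. The matrix of eigenvectors
\[
\mathsf P=\begin{pmatrix}1&\lambda_-/\kappa\\ \kappa/\lambda_+&1\end{pmatrix}
\]
and its inverse are bounded. Its derivatives in $(t,V)$ are $O(\kappa^{-3})$. Rescale its columns so that $\mathsf P^{-1}\partial_V\mathsf P$ has zero diagonal, which preserves these properties. Then
\[
\mathsf P_{x+1}^{-1}\mathsf P_x=1+\mathsf B_x+O(\kappa^{-3}\mathfrak d_x),
\]
where $\mathsf B_x$ is off-diagonal and proportional to $\nabla V_x$.

Let $\mathsf D_x=\operatorname{diag}(1,\lambda_-/\lambda_+)$, and let $\mathsf S_x$ be the off-diagonal solution of $\mathsf B_x\mathsf D_x+[\mathsf D_x,\mathsf S_x]=0$. Then $\mathsf S_{x+1}-\mathsf S_x=O(\kappa^{-3}\mathfrak d_x)$. In the bases $\mathsf P_x(1+\mathsf S_x)$, the matrix $\mathsf M_x$ becomes $\lambda_+(\mathsf D_x+O(\kappa^{-3}\mathfrak d_x))$. So the spectral radius of the product is at most
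\[
\Lambda(y)=\prod_x|\lambda_+(t_x,V_x,y)|\,e^{C\kappa^{-3}\mathfrak d_x}.
\]
The product has determinant $\prod t_x^2$. Hence
\[
|\det(\mathsf h-iy)|\le\Lambda(y)\Big(1+\Lambda(y)^{-1}\prod_xt_x\Big)^2\le\Lambda(y)\big(1+(1+cy)^{-N}\big)^2 .
\]

Insert this in the product formula
\[
\det(1+e^{-T\mathsf h})=2^Ne^{-T\Tr\mathsf h/2}\prod_{y}y^{-2N}|\det(\mathsf h-iy)|^2,
\]
where $y$ runs over the positive odd multiples of $\pi/T$. We have $\sum_y\kappa^{-3}\le CT$ and $\sum_y(1+cy)^{-N}\le CT/N$. Finally, $\log|\lambda_+|$ is the average over $k$ of $\log|V-\mu_0-2t\cos k-iy|$. So the main terms add up to
\[
\sum_x\int_{-\pi}^{\pi}\log\big(1+e^{T(2t_x\cos k+\mu_0-V_x)}\big)\frac{dk}{2\pi}\le T\sum_xP(t_x,V_x)+\frac{CN}T .\qedhere
\]
\end{proof}

\end{document}
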